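\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[text={15cm,23cm}]{geometry}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{lem}{Lemma}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{conj}[lem]{Conjecture}
\theoremstyle{definition}
\newtheorem*{rem}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\hh}{\hat h}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dlog}{\operatorname{dlog}}
\newcommand{\rad}{\operatorname{rad}}
\newcommand{\PGL}{\mathrm{PGL}}

\title{On the Markov uniqueness conjecture.\\
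$q$-Markov numbers, simple geodesics and Vojta's inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that Vojta's main conjecture implies the Markov uniqueness conjecture with at most finitely many exceptions. More generally, it implies that on every hyperbolic one-holed torus all but finitely many pairs of simple closed geodesics of equal length are related by an isometry. This covers the $q$-Markov numbers evaluated at any $q>0$, and for some $q$ exceptions do occur. We also prove that the $abc$ conjecture bounds the number of Markov triples with a given maximum. Unconditionally, we prove uniqueness at every $q>0$ that is not an algebraic unit, and Schmutz's conjecture for every once-punctured torus with a non-integral trace.
\end{abstract}

%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
%%%%%%%%%%%%%%%%%%%%

The solutions in positive integers of
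\begin{equation}\label{MarEq}
a^2+b^2+c^2=3abc
\end{equation}
are known as {\it Markov triples}, and their entries as {\it Markov numbers}. Comparing the tree of solutions with the Farey tree, one attaches a Markov number $m^t$ to every rational $t\in[0,1]$. In 1913 Frobenius~\cite{Fro} asked whether a Markov triple is determined, up to order, by its largest entry. Equivalently, is the map $t\mapsto m^t$ injective? A positive answer is the {\it uniqueness conjecture}, which is still open; see~\cite{Aig}.

Evans, Jouteur, Morier-Genoud and Ovsienko~\cite{EJMO} studied the $q$-Markov numbers $m^t_q$. These Laurent polynomials solve Kogiso's deformation~\cite{Kog} of~\eqref{MarEq},
\begin{equation}\label{qMarEq}
a^2+b^2+c^2=\lambda\,abc+3-\lambda,
\qquad\qquad \lambda=q+1+q^{-1}.
\end{equation}
They showed that $t$ can be read off from the coefficients of $m^t_q$. The difficulty of the conjecture thus lies in the passage from these polynomials to their values.

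The goal of this paper is to understand that passage. We do not prove the conjecture outright. We show that, up to finitely many exceptions, it follows from a standard conjecture of Diophantine geometry, Vojta's main conjecture~\cite{Voj}, recalled in Section~\ref{VojSec}.

\begin{thm}\label{MarThm}
Assume Vojta's main conjecture over $\Q$. Then every sufficiently large Markov number is the largest entry of exactly one Markov triple, up to order.
\end{thm}

By the work of Cohn~\cite{Coh}, Markov numbers encode the lengths of the simple closed geodesics on a particular hyperbolic torus with one cusp. Our main result is a statement about all hyperbolic one-holed tori, the hole being either a cusp or a geodesic boundary.

\begin{thm}\label{MainThm}
Assume Vojta's main conjecture. On every hyperbolic one-holed torus there are only finitely many pairs of simple closed geodesics that have the same length and are not related by an isometry.
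\end{thm}

Schmutz conjectured that a once-punctured torus never has more than six simple closed geodesics of the same length; see~\cite[Conj.~1]{MP}. We obtain this for all large lengths.

\begin{cor}\label{MainCor}
Assume Vojta's main conjecture.

(i) For every real $q>0$, the numbers $m^t_q$ and $m^{t'}_q$ are equal for only finitely many pairs $t\neq t'$.

(ii) On a given hyperbolic one-holed torus, every sufficiently large number is the length of at most six simple closed geodesics.
\end{cor}

For general $q$ the exceptions cannot be removed (compare~\cite{MP}). For instance,
$$
m^{7/8}=195025\;<\;196418=m^{1/13},
$$
whereas $m^{7/8}_q$ and $m^{1/13}_q$ are monic of degrees $14$ and $13$. They therefore agree at some $q>1$.

Part of Theorem~\ref{MarThm} survives if one assumes only the $abc$ conjecture.

\begin{thm}\label{abcThm}
Assume the $abc$ conjecture. Then every sufficiently large integer $c$ belongs to fewer than $1000$ Markov triples with $a\leq b\leq c$.
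\end{thm}

Our last statement needs no hypothesis. It confines both problems to algebraic integers.

\begin{thm}\label{UncThm}
(i) If $q>0$ is not an algebraic unit, for example if $q\neq1$ is rational, then the numbers $m^t_q$ are pairwise distinct.

(ii) Suppose that a once-punctured torus has a simple closed geodesic whose trace is not an algebraic integer. Then it has at most two simple closed geodesics of any given length.
\end{thm}

Let us compare these statements with earlier work. Uniqueness is known when one of $c$, $3c-2$, $3c+2$ has a special factorization, such as a prime power~\cite{Bar,But,Zha,Sri}. A computer verification for $c\leq10^{500000}$ is reported in~\cite{TZ}. Bugeaud, Reutenauer and Siksek~\cite{BRS} used linear forms in logarithms to compare the Fibonacci and Pell branches of the tree. For the number of triples with maximum $c$, the best known bound is $O((\log\log c)^2)$, due to Doan, Li and Nguyen~\cite{DLN}. As stressed in~\cite{GMS}, it is not known whether this number is bounded. We are not aware of an earlier derivation of boundedness, or of finiteness of the set of counterexamples, from any standard conjecture.

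The proof of Theorem~\ref{MainThm} starts from the following observation. The Markov surface carries a logarithmic volume form, and in fact is log Calabi--Yau (see~\cite{Wha}). A counterexample is a point of the fibre product of two copies of the surface over the $c$-line. This threefold has {\it two} logarithmic volume forms, whose ratio is $c$, so Vojta's inequality forces the counterexamples into a proper subvariety. Most of the work consists in excluding all subvarieties except those that come from symmetries. For this we use the fact that every triple has ancestors of much smaller height.

Several ideas are borrowed. Fibre products were used to bound numbers of rational points by Caporaso, Harris and Mazur~\cite{CHM}. Treating numbers of small height as constants comes from the theory of moving targets~\cite{Voj2}, and our language is close to that of globally valued fields~\cite{BDHS}. Theorem~\ref{abcThm} combines a classical congruence modulo $c^2$ (see~\cite{But,Sri}) with methods developed for lattice points on circles~\cite{CC,CG}. The convexity argument in Theorem~\ref{UncThm} follows McShane~\cite{McS}.

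The text is arranged as follows. Section~\ref{CompSec} collects the properties of traces that we need. In Section~\ref{SmallSec} we attach an algebraic variety to a sequence of counterexamples. Section~\ref{GeoSec} contains two geometric lemmas, and Section~\ref{ProofSec} the proof of the main theorem. Theorems~\ref{abcThm} and~\ref{UncThm} are proved in Sections~\ref{abcSec} and~\ref{UncSec}, which depend only on Section~\ref{CompSec}. Section~\ref{FurSec} lists some questions.

%%%%%%%%%%%%%%%%%%%%
\section{A compendium on traces of simple geodesics}\label{CompSec}
%%%%%%%%%%%%%%%%%%%%

\subsection{Trace triples}\label{TripSec}

Let $M$ be a hyperbolic one-holed torus. A {\it geodesic} will mean an unoriented simple closed geodesic other than the boundary. Geodesics correspond to primitive classes $v\in H_1(M,\Z)$, up to sign. We write $\ell(v)$ for the length and call $\tau(v)=2\cosh(\ell(v)/2)>2$ the {\it trace}. The following facts are classical; see~\cite{Gol,MR,Aig}.

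\begin{enumerate}
\item
For every basis $(u,v)$ of $H_1(M,\Z)$, the {\it trace triple} $(x,y,z)=(\tau(u),\tau(u+v),\tau(v))$ lies on the surface
\begin{equation}\label{XEq}
X:\qquad x^2+y^2+z^2-xyz=\kappa .
\end{equation}
The constant $\kappa\leq0$ depends only on $M$, and $\kappa=0$ for a cusp. The numbers $\tau(u\pm v)$ are the two roots of
\begin{equation}\label{Vieta}
Z^2-\tau(u)\tau(v)\,Z+\tau(u)^2+\tau(v)^2-\kappa .
\end{equation}

\item
Two bases with the same trace triple are related by an isometry of $M$. Every real triple with $x,y,z>2$ and $x^2+y^2+z^2\leq xyz$ comes from some torus. The group $\PGL(2,\Z)$ acts properly discontinuously on the set of these triples by change of basis.

\item
The function $\ell$ extends to a norm on $H_1(M,\R)$, and the triangle inequality is strict for non-proportional integer classes. In particular, only finitely many geodesics have trace below a given bound.

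\item
For every primitive $w=(d,e)\in\Z^2$ there is a polynomial $\theta_w\in\Z[x,y,z]$, independent of $M$, with $\tau(du+ev)=\theta_w(x,y,z)$. These polynomials satisfy~\eqref{Vieta} identically on $X$. If $A,B$ are matrices of determinant~$1$ with $(\Tr A,\Tr AB,\Tr B)=(x,y,z)$, and $d,e\geq0$, then $\theta_w$ is the trace of the Christoffel word with $d$ letters $A$ and $e$ letters $B$.
\end{enumerate}

\subsection{$q$-Markov numbers as traces}\label{qSec}

Let $q>0$, so that $\lambda\geq3$. Multiplying $a,b,c$ by $\lambda$ turns~\eqref{qMarEq} into~\eqref{XEq} with $\kappa=\lambda^2(3-\lambda)$. Let $M_q$ be the torus with $\tau(u)=\tau(v)=\tau(u-v)=\lambda$. The recurrence~\cite[Prop.~2]{EJMO} and~\eqref{Vieta} give
\begin{equation}\label{qTr}
\tau(su+rv)=\lambda\,m^{r/s}_q .
\end{equation}
The three geodesics of trace $\lambda$ are the shortest ones, and the isometries of $M_q$ permute them in all six ways. Hence the labels $t=r/s\in[0,1]$ list the geodesics of $M_q$ up to isometry, each exactly once.

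\subsection{Cohn matrices in diagonal form}\label{DiagSec}

Given a basis $(u,v)$ with trace triple $(x,y,z)$, define $\omega>1$, $\alpha$ and $\delta$ by
\begin{equation}\label{Coord}
z=\omega+\omega^{-1},\qquad
\alpha=\frac{y-\omega^{-1}x}{\omega-\omega^{-1}},\qquad
\delta=\frac{\omega x-y}{\omega-\omega^{-1}} .
\end{equation}
It follows from~\eqref{XEq} and~\eqref{Vieta} that
\begin{equation}\label{Twist}
\tau(u+jv)=\alpha\omega^j+\delta\omega^{-j}\quad(j\in\Z),
\qquad\qquad
\alpha\delta=\rho:=1+\frac{4-\kappa}{z^2-4}.
\end{equation}
In particular $\alpha,\delta>0$. Replacing $u$ by $u+jv$ multiplies $\alpha$ by $\omega^j$. Replacing $v$ by $-v$ exchanges $\alpha$ and $\delta$.

\begin{lem}\label{ExpLem}
Let $0\leq e<d$ be coprime. Then
$$
\tau(du+ev)=\sum_{j=0}^d c_j\,\alpha^{d-2j},
$$
where the $c_j$ are positive and are given by polynomials in $\omega^{\pm1},\rho$ that depend only on $(d,e)$. One has $c_0=\omega^e$ and $c_d=\rho^d\omega^{-e}$. If $d\geq2$, then
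$$
c_1=(\rho-1)\,\omega^{e}\left(d-e+e\omega^{-2}\right),
\qquad
c_{d-1}=(\rho-1)\,\rho^{d-2}\omega^{-e}\left(d-e+e\omega^{2}\right).
$$
\end{lem}

\begin{proof}
Put $\beta=\sqrt{\rho-1}>0$ and take
$$
A=\begin{pmatrix}\alpha&\beta\\ \beta&\rho/\alpha\end{pmatrix},
\qquad
B=\begin{pmatrix}\omega&0\\0&\omega^{-1}\end{pmatrix},
$$
with rows and columns indexed by $+1,-1$. The Christoffel word is conjugate to $AB^{e_1}\cdots AB^{e_d}$, where $e_i\in\{0,1\}$ and $\sum e_i=e$. Its trace is the sum of $\prod_i A_{s_{i-1}s_i}\,\omega^{e_is_i}$ over all cyclic sequences of signs $(s_1,\ldots,s_d)$. Each term is a positive multiple of $\alpha^{s_1+\cdots+s_d}$ and contains an even power of $\beta$. The four formulas come from the sequences with $0$, $d$, $1$ and $d-1$ negative signs.
\end{proof}

\subsection{Non-archimedean absolute values}

The next lemma is an exact form of Zagier's comparison of the Markov tree with the Euclid tree~\cite{Zag}. We write $\log^+=\max(\log,0)$.

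\begin{lem}\label{TropLem}
Let $P$ be a point of $X$ over a field with a non-archimedean absolute value such that $|\kappa|\leq1$. There is a linear form $L:\Z^2\to\R$ such that
$$
\log^+|\theta_w(P)|=|L(w)|\qquad\text{for all primitive }w .
$$
\end{lem}

\begin{proof}
Put $l(w)=\log^+|\theta_w(P)|$. Let $(u,v)$ be a basis of $\Z^2$ with $a=l(u)\leq b=l(v)$. We claim that, as unordered pairs,
\begin{equation}\label{Euclid}
\{l(u+v),\,l(u-v)\}=\{b+a,\,b-a\}.
\end{equation}
Consider the polynomial~\eqref{Vieta}. If $b=0$, its roots have absolute value at most $1$. If $a=0<b$, its constant term has absolute value $\exp(2b)$ and its middle coefficient at most $\exp(b)$, so both roots have absolute value $\exp(b)$. If $a>0$, the middle coefficient has absolute value $\exp(a+b)$, and the constant term at most $\exp(2b)$, with equality when $a<b$. The roots then have absolute values $\exp(a+b)$ and at most $\exp(b-a)$, with equality when $a<b$. This proves~\eqref{Euclid}.

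We can therefore choose $L$ with $|L|=l$ at $u$, $v$ and $u+v$. The function $|L|$ also satisfies~\eqref{Euclid}, and this rule determines the values on a triangle of the Farey tessellation from those on an adjacent one. Hence $l=|L|$.
\end{proof}

\subsection{Heights of traces}

Let $h$ denote the absolute logarithmic Weil height; see~\cite{BG}.

\begin{lem}\label{HeightLem}
(i) Every geodesic of sufficiently large trace $z$ is the second member of a basis whose trace triple satisfies $x,y<z$ and $xy<2z$.

(ii) If the traces of $M$ are algebraic, there is a constant $C_0$ such that $h(\tau(v))\leq C_0\log\tau(v)$ for every geodesic $v$.
\end{lem}

\begin{proof}
(i) Consider a trace triple ordered as $x\leq y\leq z$, and let $z^*=xy-z$. If $z^*\geq y$, the monic polynomial with roots $z,z^*$ is non-negative at $y$, that is, $(x-2)y^2\leq x^2-\kappa$. Since $y\geq x$, this bounds $x$. Since $x-2$ is bounded away from $0$, it then bounds $y$, and so $z<xy$. Thus for large $z$ we have $z^*<y$, whence $z>xy/2>y$.

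Now take, among the triples containing a given geodesic of large trace, one with the least sum. If another member were the longest, replacing its trace $z$ by $z^*$ would decrease the sum. So the given geodesic is the longest.

(ii) Let $(x,y,z)$ be as in (i). As $z$ is a root of $Z^2-xyZ+x^2+y^2-\kappa$, at every place $|z|$ is at most a constant times $\max(1,|x|)\max(1,|y|)$, and the constant is $1$ at almost all places. So there is $C_1\geq0$ with
$$
h(z)+C_1\leq\bigl(h(x)+C_1\bigr)+\bigl(h(y)+C_1\bigr),
\qquad\text{while}\qquad
\log\frac z2\geq\log\frac x2+\log\frac y2 .
$$
Choose $C_0$ so that $h(\tau)+C_1\leq C_0\log(\tau/2)$ for the finitely many traces not covered by~(i). This inequality then holds for all traces by induction.
\end{proof}

%%%%%%%%%%%%%%%%%%%%
\section{The variety of a sequence of counterexamples}\label{SmallSec}
%%%%%%%%%%%%%%%%%%%%

\subsection{Vojta's conjecture}\label{VojSec}

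Let $K$ be a number field and $S$ a finite set of places containing the archimedean ones. The height attached to a divisor $\D$ splits as $h_\D=m_S(\D,\cdot)+N_S(\D,\cdot)$, the sums of the local heights at the places inside and outside $S$. The following is~\cite[Conj.~3.4.3]{Voj}; see also~\cite[Ch.~14]{BG}.

\begin{conj}[Vojta]\label{VojConj}
Let $\Y$ be a smooth projective variety over $K$ with canonical class $K_\Y$. Let $\D$ be a normal crossing divisor and $H$ an ample divisor on $\Y$. For every $\varepsilon>0$,
$$
m_S(\D,Q)+h_{K_\Y}(Q)\leq\varepsilon\,h_H(Q)+O(1)
$$
for all $Q\in\Y(K)$ outside a proper Zariski closed subset.
\end{conj}

\subsection{Numbers of small height}\label{FieldSec}

Until Section~\ref{EndSec} we assume that the traces of $M$ are algebraic. They then lie in the ring of $S$-integers of a number field $K\subset\R$, for a suitable $S$.

Suppose that the conclusion of Theorem~\ref{MainThm} fails for $M$. There are then geodesics $v_n,v'_n$ with the same trace $z_n\to\infty$, such that
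\begin{equation}\label{NoIso}
\text{no isometry of $M$ takes $v_n$ to $v_n'$.}
\end{equation}
By Lemma~\ref{HeightLem}, they belong to bases $(u_n,v_n)$ and $(u'_n,v'_n)$ with trace triples
$$
P_n=(x_n,y_n,z_n),\qquad P'_n=(x'_n,y'_n,z_n),
$$
all of whose entries have height at most $C_0\log z_n$.

Fix a non-principal ultrafilter $\U$ on the set of indices. Limits, and the words ``almost all $n$'', refer to $\U$. Sequences that agree for almost all $n$ are identified. Let $F$ be the field of sequences $f=(f_n)$ in $K$ with $h(f_n)=O(\log z_n)$, and put
$$
\hh(f)=\lim\frac{h(f_n)}{\log z_n},
\qquad
\nu(f)=\lim\frac{\log|f_n|}{\log z_n},
\qquad
k=\{f\in F:\ \hh(f)=0\}.
$$
The usual bounds for the height of a sum, a product and a root of a polynomial show that $k$ is a subfield containing $K$, and that it is algebraically closed in $F$. For $f\neq0$ we have $|\nu(f)|\leq[K:\Q]\,\hh(f)$. So $\exp\nu$ is a non-archimedean absolute value on $F$, trivial on $k$.

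Our sequences define two points $P=(x,y,z)$ and $P'=(x',y',z)$ of $X(F)$. Since $\nu(z)=1$,
\begin{equation}\label{zPos}
\hh(z)>0 .
\end{equation}
Algebraic extensions of $F$ will be taken inside the algebraically closed field $\C^\U$ of all complex sequences. Thus the quantities~\eqref{Coord} make sense for $P$ and $P'$, and an identity between them holds for almost all $n$. The algebraic closure $\bar k$ is linearly disjoint from $F$ over $k$.

\subsection{Heights of divisors}

Let $E=k(x,y,x',y',z)\subset F$. By resolution of singularities, $E$ is the function field of a smooth projective variety $Y$ over $k$ such that

\begin{itemize}
\item each of $x,y,x',y',z$ defines a morphism $Y\to\PP^1$;
\item the union $D$ of the poles of these five functions has simple normal crossings.
\end{itemize}

\noindent
The variety $Y$ is geometrically irreducible, and $1\leq\dim Y\leq3$.

\begin{prop}\label{HProp}
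On the divisor classes of $Y$ and of its smooth blow-ups there is an additive real function $\hh$, compatible with pull-back, with the following properties.

(i) If a non-constant $f\in E$ defines a morphism to $\PP^1$, then $\hh\bigl((f)_\infty\bigr)=\hh(f)$.

(ii) The function $\hh$ is non-negative on effective classes and positive on ample ones.

(iii) If Conjecture~\ref{VojConj} holds over $K$, then $\hh(K_Y+D)\leq0$.
\end{prop}

\begin{proof}
The variety $Y$, the five functions and any finite set of divisors are defined over a subfield $k_1\subset k$ finitely generated over $K$. Write $k_1=K(T)$, with $T$ smooth and projective. Choose a smooth projective $K$-variety $\Y$ with a morphism to $T$ whose generic fibre is the model of $Y$ over $k_1$. After blowing up outside the generic fibre, we may assume that the five functions are morphisms $\Y\to\PP^1$ and that the closure $\D$ of $D$ has normal crossings.

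The inclusion $K(\Y)\subset F$ defines points $Q_n\in\Y(K)$. They avoid any given proper closed subset for almost all $n$, and all their heights are $O(\log z_n)$. Given a class on $Y$, extend it to a class $\mathcal L$ on $\Y$, and let its height $\hh$ be $\lim h_{\mathcal L}(Q_n)/\log z_n$.

This limit is non-negative when $\mathcal L$ is effective. It vanishes on classes pulled back from $T$, because $k_1\subset k$. A prime divisor that does not dominate $T$ is contained in the pull-back of an effective divisor of $T$, so the limit vanishes on it too. Hence $\hh$ does not depend on the extension $\mathcal L$. Any two models are dominated by a third, so functoriality of heights shows that $\hh$ is well defined and gives (i). If $H$ is ample, then $mH-(z)_\infty$ is equivalent to an effective divisor for large $m$. Together with~\eqref{zPos}, this completes (ii).

The divisor $\D$ is contained in the poles of five functions whose values at $Q_n$ are $S$-integers. Therefore $N_S(\D,Q_n)=O(1)$. Conjecture~\ref{VojConj} gives $h_{K_\Y+\D}(Q_n)\leq\varepsilon\log z_n+O(1)$ for every $\varepsilon>0$ and almost all $n$. Since $K_\Y+\D$ extends $K_Y+D$, we obtain (iii).
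\end{proof}

\subsection{Rational and irrational type}

Apply Lemma~\ref{TropLem} to the point $P$ and the absolute value $\exp\nu$. Each $\theta_w(P_n)$ is the trace of a geodesic of $M$. Hence $\nu(\theta_w(P))\geq0$, and by Lemma~\ref{HeightLem} we obtain a linear form $L$ with
\begin{equation}\label{Anc}
\nu\bigl(\theta_w(P)\bigr)=|L(w)|,
\qquad\qquad
\hh\bigl(\theta_w(P)\bigr)\leq C_0\,|L(w)| .
\end{equation}
Note that $|L(0,1)|=\nu(z)=1$. We say that $P$ has {\it rational type} if $L(w)=0$ for some primitive $w$, and {\it irrational type} otherwise. The type of $P'$ is defined in the same way.

\begin{lem}\label{TypeLem}
(i) If $P$ has irrational type, then $k[P]=k[x,y,z]$ is the coordinate ring of $X$ over $k$.

(ii) Suppose that $L(w)=0$, and let $(u,w)$ be a basis of $\Z^2$. Denote by $\xi$ and $\sigma$ the quantities $\omega$ and $\alpha$ of~\eqref{Coord} for the triple $(\theta_u(P),\theta_{u+w}(P),\theta_w(P))$. Then $\xi\in\bar k$, $\sigma\notin\bar k$, and $\bar k[P]=\bar k[\sigma,\sigma^{-1}]$.
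\end{lem}

\begin{proof}
(i) The number $\nu(x)$ is irrational, so the monomials $x^iz^j$ have distinct absolute values. As $\nu$ is trivial on $k$, the elements $x,z$ are algebraically independent over $k$.

(ii) By~\eqref{Anc} we have $\theta_w(P)\in k$, so $\xi\in\bar k$. Any two trace triples generate the same ring. By~\eqref{Coord} and~\eqref{Twist}, over $\bar k$ this ring is $\bar k[\sigma,\sigma^{-1}]$. It contains $z$, so $\sigma\notin\bar k$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%
\section{Geometry of the cubic surface}\label{GeoSec}
%%%%%%%%%%%%%%%%%%%%

The surface $X$ is normal. It is smooth, except at the origin when $\kappa=0$. The fibres of $z:X\to\mathbb A^1$ are reduced conics, and since $\kappa\neq4$ the only critical points of this map are $(0,0,\pm\sqrt\kappa)$. The generic fibre is geometrically irreducible, so $\bar k(z)$ is algebraically closed in $\bar k(X)$.

\subsection{Logarithmic forms}

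Consider the forms
$$
\Omega=dz\wedge\frac{dx}{2y-xz},
\qquad\qquad
\eta=dz\wedge\frac{dx}{2y-xz}\wedge\frac{dx'}{2y'-x'z}.
$$
The first is the Poincar\'e residue, which is regular and nowhere zero on the smooth part of~$X$. The second is regular on the part of $X\times_{\mathbb A^1}X$ where $z^2\neq\kappa$.

\begin{lem}\label{LogLem}
(i) If $\dim Y=3$, then $\dv(\eta)+D\geq0$ and $\dv(z\eta)+D\geq0$ on $Y$.

(ii) If $\dim Y=2$ and $P$ has irrational type, then $\dv(\Omega)+D\geq0$ on $Y$.
\end{lem}

\begin{proof}
Let $\Gamma$ be a prime divisor of $Y$. For a form $\varphi$ of top degree put $a(\varphi)=\ord_\Gamma\varphi+1$. In a finite extension of $E$ this number is multiplied by the ramification index, so its sign can be computed there. If $\varphi$ is a wedge product of logarithmic differentials, then $a(\varphi)\geq0$.

By~\eqref{Twist} we have $2y-xz=(\alpha-\delta)(\omega-\omega^{-1})$, and $dx\equiv(\alpha-\delta)\dlog\alpha$ modulo $dz$. Therefore
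\begin{equation}\label{Forms}
\Omega=\frac{dz}{\omega-\omega^{-1}}\wedge\dlog\alpha,
\qquad\qquad
\eta=\frac{dz}{z^2-4}\wedge\dlog\alpha\wedge\dlog\alpha' .
\end{equation}
Each form is non-zero in the case where it is considered. The identities
$$
\frac{dz}{\omega-\omega^{-1}}=\dlog\omega,
\qquad
\frac{dz}{z^2-4}=\frac14\dlog\frac{z-2}{z+2},
\qquad
\frac{z\,dz}{z^2-4}=\frac12\dlog(z^2-4)
$$
show that $\Omega$, $\eta$ and $z\eta$ have at most a simple pole along $\Gamma$.

It remains to exclude a pole when $\Gamma\not\subset D$. The five coordinates are then regular along $\Gamma$. If $z^2-\kappa$ does not vanish along $\Gamma$, the forms are pull-backs of regular forms. Otherwise, after extending the constants, $z-z_0$ vanishes along $\Gamma$ for some $z_0$ with $z_0^2=\kappa\neq4$. The denominators in~\eqref{Forms} are then units. Writing $dz=(z-z_0)\dlog(z-z_0)$, we get $a>0$.
\end{proof}

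\subsection{Coverings}

\begin{lem}\label{CovLem}
A finite extension of $\bar k(X)$ that is unramified along every curve of the affine surface $X$ is trivial.
\end{lem}

\begin{proof}
By the Lefschetz principle we may work over $\C$. By purity of the branch locus, the extension defines a connected unramified covering of the smooth part $X^\circ$ of $X$.

The field $\C(z)$ is algebraically closed in the extension. Indeed, a non-trivial finite extension of $\C(z)$ ramifies over some $z_0\in\C$, and since the conic $z=z_0$ is reduced, our extension would ramify along it. So the covering remains connected over a general conic $z=z_0$. Such a conic is isomorphic to $\C^*$, and a loop around one of its punctures permutes the sheets transitively.

The projective closure of $X$ is $(x^2+y^2+z^2)s-xyz=\kappa s^3$. It is smooth along the connected curve $\Lambda=\{s=z=0,\ xy\neq0\}$, for which $s$ is a local equation. The general conic meets $\Lambda$ transversally at its punctures, so our loop is a meridian of $\Lambda$. The affine line
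$$
z=2,\qquad x-y=\sqrt{\kappa-4}
$$
lies in $X^\circ$, and its closure also meets $\Lambda$ transversally. A large circle in this line is a contractible meridian. All meridians of $\Lambda$ are conjugate, so the covering has one sheet.
\end{proof}

%%%%%%%%%%%%%%%%%%%%
\section{Proof of the main theorem}\label{ProofSec}
%%%%%%%%%%%%%%%%%%%%

We assume Conjecture~\ref{VojConj} over $K$, and reach a contradiction for each value of $\dim Y$.

\subsection{Dimension three}\label{Dim3}

By Lemma~\ref{LogLem}, both $\Delta=\dv(\eta)+D$ and $\Delta+\dv(z)$ are effective. Hence $\Delta\geq(z)_\infty$, and Proposition~\ref{HProp} gives
$$
\hh(z)\leq\hh(\Delta)=\hh(K_Y+D)\leq0 .
$$
This contradicts~\eqref{zPos}.

\subsection{Dimension two}\label{Dim2}

A point of rational type is algebraic over $k(z)$ by Lemma~\ref{TypeLem}. So one of the two points, say $P$, has irrational type, and $E$ is a finite extension of $k(P)=k(X)$.

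Call a prime divisor $\Gamma\subset Y$ {\it interior} if $x,y,z$ are regular at its generic point and map it dominantly to a curve of $X$. The map $(x,y,z)$ is proper over $X$, and finite over the generic point of every curve. Thus the interior divisors correspond to all the valuations of $E$ that lie above curves of $X$. The next lemma is the key step.

\begin{lem}\label{PosLem}
Every interior divisor $\Gamma$ satisfies $\hh(\Gamma)>0$.
\end{lem}

\begin{proof}
Since the kernel of $L$ is irrational, there is a sequence of primitive vectors $w$ with $L(w)\to0$ and $\|w\|\to\infty$. In what follows $w$ is far along this sequence, and $c,C$ are positive constants independent of $w$.

Let $Y_w\to Y$ be a smooth blow-up on which $\theta_w=\theta_w(P)$ is a morphism to $\PP^1$, and let $\Phi$ be its polar divisor. Then $\Phi$ is nef and $\Phi^2=0$. By~\eqref{Anc},
\begin{equation}\label{PhiSmall}
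\hh(\Phi)\leq C_0\,|L(w)|\longrightarrow0 .
\end{equation}
Fix an ample divisor $H$ on $Y$. We keep the letters $H$ and $\Gamma$ for the pull-backs to $Y_w$, and denote the strict transform of $\Gamma$ by $\Gamma_w$.

The poles of $\theta_w$ on $Y$ lie in $D$. By Lemma~\ref{TropLem}, applied to the order of vanishing along each component of $D$, their orders are $O(\|w\|)$. The projection formula gives
$$
\Phi\cdot H\leq C\|w\| .
$$
Since $\Gamma$ is interior, its function field has a place where one of $x,y,z$ has a pole. By Lemma~\ref{TropLem}, the order of the pole of $\theta_w|_\Gamma$ at this place is $|L_\Gamma(w)|$, where $L_\Gamma$ is a non-zero linear form with integer coefficients. It is not proportional to $L$, so $\|w\|=O(|L(w)|+|L_\Gamma(w)|)$. Therefore
$$
\Phi\cdot\Gamma\;\geq\;\Phi\cdot\Gamma_w\;\geq\;|L_\Gamma(w)|\;\geq\;c\|w\| .
$$

Put $N=\Gamma+\Phi$. The only curve that can meet $\Gamma$ negatively is $\Gamma_w$, and $N\cdot\Gamma_w\geq\Gamma^2+c\|w\|>0$. So $N$ is nef. Moreover,
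$$
N^2=\Gamma^2+2\,\Gamma\cdot\Phi\geq c\|w\|,
\qquad\qquad
N\cdot H\leq2C\|w\| .
$$
Fix a rational number $\varepsilon$ with $0<\varepsilon<c/(4C)$. Then $(N-\varepsilon H)^2>0$ and $(N-\varepsilon H)\cdot N>0$. By the Riemann--Roch theorem, a positive multiple of the class $N-\varepsilon H$ is effective. Hence
$$
\hh(\Gamma)+\hh(\Phi)\geq\varepsilon\,\hh(H)>0 .
$$
The number $\varepsilon\hh(H)$ does not depend on $w$, so the lemma follows from~\eqref{PhiSmall}.
\end{proof}

\begin{prop}\label{RingProp}
The rings $k[P]$ and $k[P']$ are equal.
\end{prop}

\begin{proof}
The divisor $\Delta=\dv(\Omega)+D$ is effective by Lemma~\ref{LogLem}, and $\hh(\Delta)\leq0$ by Proposition~\ref{HProp}. By Lemma~\ref{PosLem}, it has no interior component. Along an interior divisor with ramification index $r$ over $X$, the form $\Omega$ vanishes to order $r-1$. So every interior divisor is unramified and is not contained in $D$.

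By the first property and Lemma~\ref{CovLem}, $E=k(P)$. By the second, $x'$ and $y'$ have no pole along any curve of the normal surface $X$. Thus $k[P']\subset k[P]$.

If $P'$ had rational type, Lemma~\ref{TypeLem} would give a non-constant unit $\sigma'$ of $\bar k[X]$ that is algebraic over $\bar k(z)$. Then $\sigma'$ would be a rational function of $z$ with no finite zero or pole, which is impossible. So $P'$ has irrational type, and the opposite inclusion follows by symmetry.
\end{proof}

The points $P$ and $P'$ have the same $\omega$ and $\rho$. Adjoining $k(\omega)$ to both rings, we get
$$
k(\omega)[\alpha,\alpha^{-1}]=k(\omega)[\alpha',\alpha'^{-1}].
$$
Hence $\alpha'=\gamma\alpha$ or $\alpha'=\gamma\delta$, with $\gamma\in k(\omega)^*$. Replacing $v_n$ by $-v_n$ exchanges $\alpha$ and $\delta$ and does not change $k[P]$. So we may assume that $\alpha'=\gamma\alpha$ and $\delta'=\gamma^{-1}\delta$, that is,
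\begin{equation}\label{Lin}
y'-\omega^{-1}x'=\gamma\,(y-\omega^{-1}x),
\qquad\qquad
\omega x'-y'=\gamma^{-1}(\omega x-y).
\end{equation}
Thus $x'$ and $y'$ are linear forms in $x,y$ over $k(\omega)$. The monomials $y^j$ and $xy^j$ form a basis of $k[P]$ over $k[z]$, and remain independent over $k(\omega)$. The coefficients of the two linear forms therefore lie in $k[z]$.

Let $f,g\in k[z]$ be the coefficients of $y$ in $x'$ and $y'$. By~\eqref{Lin}, $\gamma=g-\omega^{-1}f$ and $\gamma^{-1}=g-\omega f$. So $\gamma$ is a Laurent polynomial in $\omega$ with $\gamma(\omega)\gamma(\omega^{-1})=1$, and hence $\gamma=\pm\omega^j$. The sign is positive because $\alpha,\alpha'>0$.

By~\eqref{Twist}, the bases $(u_n+jv_n,v_n)$ and $(u'_n,v'_n)$ have the same trace triple for almost all~$n$. They are related by an isometry, contrary to~\eqref{NoIso}.

\subsection{Dimension one}\label{Dim1}

Here both points have rational type. Let $w,u,\xi,\sigma$ be as in Lemma~\ref{TypeLem}(ii), and let $\rho$ now denote the quantity~\eqref{Twist} for the basis $(u,w)$. Since $w\neq\pm(0,1)$, we can choose $u$ so that
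$$
(0,1)=du+ew,\qquad0\leq e<d .
$$
Use the same letters with primes for $P'$. Lemma~\ref{ExpLem}, with $\xi,\sigma$ in place of $\omega,\alpha$, gives
\begin{equation}\label{TwoExp}
z=\sum_{j=0}^{d}c_j\,\sigma^{d-2j}=\sum_{j=0}^{d'}c'_j\,\sigma'^{\,d'-2j},
\end{equation}
where the coefficients lie in $\bar k$ and are positive.

By Proposition~\ref{HProp}, the class $K_Y+D$ is not ample, so its degree is at most $0$. The zeros and poles of $\sigma$ lie in $D$, so $D$ has at least two geometric points. Therefore $Y\setminus D$ is isomorphic over $\bar k$ to the multiplicative group. If $T$ is a coordinate on it, the units $\sigma$ and $\sigma'$ are constant multiples of $T^m$ and $T^{m'}$, with $m,m'\neq0$. Replacing $w$ by $-w$, and choosing $u$ again, changes the sign of $m$. So we may assume that $m,m'>0$.

Comparing the numbers of terms and the degrees in~\eqref{TwoExp}, we find $d=d'$ and $m=m'$. Thus $\sigma'=\gamma\sigma$ with $\gamma\in\bar k$, and
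\begin{equation}\label{Comp}
c_j=\gamma^{d-2j}c'_j,\qquad0\leq j\leq d .
\end{equation}
Fix an index $n$ for which these identities hold. All the quantities in them are now positive real numbers.

From $c_0c_d=c'_0c'_d$ we get $\rho=\rho'$, and so $\xi=\xi'$ by~\eqref{Twist}. The case $j=0$ of~\eqref{Comp} then gives $\gamma=\xi^{(e-e')/d}$.

We claim that $e=e'$. This is clear if $d=1$. If $d\geq2$, then $e,e'\geq1$, and
$$
c_1c_{d-1}=(\rho-1)^2\rho^{d-2}\left(d^2+e(d-e)(\xi-\xi^{-1})^2\right).
$$
Since $c_1c_{d-1}=c'_1c'_{d-1}$, either $e'=e$ or $e'=d-e$. In the second case put $\zeta=\xi^{2/d}>1$. The case $j=1$ of~\eqref{Comp} becomes $e'\zeta^{e}+e\zeta^{-e'}=e\zeta^{e'}+e'\zeta^{-e}$, that is,
$$
\frac{\zeta^{e}-\zeta^{-e}}{e}=\frac{\zeta^{e'}-\zeta^{-e'}}{e'} .
$$
The function $\sinh(s)/s$ is strictly increasing for $s>0$, so again $e=e'$.

It follows that $\gamma=1$ and $\sigma=\sigma'$. Regard $(u,w)$ and $(u',w')$ as bases of $H_1(M,\Z)$, by means of $(u_n,v_n)$ and $(u'_n,v'_n)$ respectively. They have the same trace triple, so they are related by an isometry. This isometry takes $v_n=du+ew$ to $v'_n=du'+ew'$, contrary to~\eqref{NoIso}.

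\subsection{End of the proof}\label{EndSec}

We have proved Theorem~\ref{MainThm} for tori with algebraic traces, using Conjecture~\ref{VojConj} only over the field generated by the traces.

Let $M$ be arbitrary, with a trace triple $p\in\R^3$, and let $V$ be the smallest variety over $\Q$ containing $p$. Take a small open box around $p$ with rational vertices. The real points of $V$ in this box with $x^2+y^2+z^2\leq xyz$ form a non-empty semialgebraic set defined over $\Q$. Such a set contains a point $\tilde p$ with algebraic coordinates, and $\tilde p$ defines a torus $\tilde M$.

Every equality $\theta_w(p)=\theta_{w'}(p)$ holds on $V$, hence at $\tilde p$. If the box is small enough, proper discontinuity shows that the stabilizer of $\tilde p$ in $\PGL(2,\Z)$ is contained in that of $p$. So a pair of geodesics of equal length that is not related by an isometry of $M$ gives such a pair on $\tilde M$. Theorem~\ref{MainThm} follows.

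Corollary~\ref{MainCor}(i) is the case $M=M_q$, by Section~\ref{qSec}. Theorem~\ref{MarThm} is the case $q=1$, where $K=\Q$. For Corollary~\ref{MainCor}(ii), note that the isometries act on geodesics through a finite subgroup of $\PGL(2,\Z)$, and such a subgroup has order at most six.

%%%%%%%%%%%%%%%%%%%%
\section{Bounded multiplicity from the $abc$ conjecture}\label{abcSec}
%%%%%%%%%%%%%%%%%%%%

The $abc$ conjecture states that, for every $\varepsilon>0$, coprime non-zero integers with $A+B+C=0$ satisfy $|A|=O_\varepsilon\bigl(\rad(ABC)^{1+\varepsilon}\bigr)$, where $\rad$ is the product of the distinct prime factors. We assume it and prove Theorem~\ref{abcThm}. All terms $o(1)$ refer to $c\to\infty$ and are uniform in the triples.

\subsection{Colouring the triples}

Let $(a_i,b_i,c)$ be distinct Markov triples with $a_i\leq b_i\leq c$. Their entries are pairwise coprime~\cite{Aig}, and $a_ib_i\leq c$ for large $c$ by the proof of Lemma~\ref{HeightLem}(i). Write $b_i/a_i=c^{2r_i}$, so that $0\leq r_i\leq\frac12$. For $i\neq j$ the integer $d_{ij}=a_ib_j-a_jb_i$ is non-zero, and
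\begin{equation}\label{dBound}
|d_{ij}|\leq\max(a_ib_j,a_jb_i)\leq c^{1+|r_i-r_j|}.
\end{equation}

Since $c$ divides $a_i^2+b_i^2$, it is not divisible by $4$. Let $p$ be an odd prime factor of $c$, and $p^e$ its exact power in $c$. By~\eqref{MarEq}, each ratio $a_i/b_i$ is a root of $Z^2-3cZ+1$ modulo $p^{2e}$. The discriminant is prime to $p$, so there are exactly two roots. Thus $p$ colours the indices in two colours, and $p^{2e}$ divides $d_{ij}$ whenever $i$ and $j$ have the same colour.

\subsection{Four triples}

Take four indices, numbered so that $r_1\leq r_2\leq r_3\leq r_4$. Write the odd part of $c$ as $UVW$, where $U$, $V$, $W$ collect the prime powers whose colouring splits the four indices as $4+0$, $3+1$, $2+2$, respectively.

\begin{lem}\label{FourLem}
One has $U^4/W\leq c^{2(r_4-r_1)+o(1)}$.
\end{lem}

\begin{proof}
Write $W=W_1W_2W_3$ according to the splittings $12|34$, $13|24$, $14|23$. There are non-zero integers $n_1,n_2,n_3$ with
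$$
d_{12}d_{34}=U^4V^2W_1^4n_1,\qquad
d_{13}d_{24}=U^4V^2W_2^4n_2,\qquad
d_{14}d_{23}=U^4V^2W_3^4n_3 .
$$
The Pl\"ucker relation becomes
$$
W_1^4n_1-W_2^4n_2+W_3^4n_3=0 .
$$
Let $g$ be the greatest common divisor of the three terms. The $W_i$ are pairwise coprime, so $g^2$ divides $n_1n_2n_3$. After division by $g$, the product of the three terms has radical at most $W|n_1n_2n_3|/g^2$. All these numbers are at most $c^{O(1)}$, so the $abc$ conjecture gives $W_2^4|n_2|\leq c^{o(1)}\,W|n_1n_2n_3|$. Multiplying by $U^8V^4W_1^4W_3^4/(W|n_2|)$ and using~\eqref{dBound}, we obtain
$$
U^8V^4W^3\leq c^{o(1)}\,|d_{12}d_{34}d_{14}d_{23}|\leq c^{4+2(r_4-r_1)+o(1)} .
$$
It remains to divide by $(UVW)^4\geq c^4/16$.
\end{proof}

\subsection{Averaging}

Suppose that $62$ of the numbers $r_i$ lie in an interval of length $\frac1{32}$. By Lemma~\ref{FourLem}, the mean of $\log(U^4/W)$ over all sets of four of these indices is at most $\left(\frac1{16}+o(1)\right)\log c$.

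On the other hand, a prime power $p^e$ whose colour classes have sizes $j$ and $62-j$ contributes to this mean $\log p^e$ times
$$
\frac{4\binom j4+4\binom{62-j}4-\binom j2\binom{62-j}2}{\binom{62}4}
\;\geq\;
\frac{8\binom{31}4-\binom{31}2^2}{\binom{62}4}
=\frac{35495}{557845}>\frac1{16}.
$$
Indeed, at $j=31$ the sum of the first two terms is smallest and the subtracted product is largest. The numbers $\log p^e$ add up to at least $\log(c/2)$, so this is a contradiction for large $c$.

Cutting $[0,\frac12]$ into $16$ equal intervals, we find at most $16\cdot61=976$ triples. This proves Theorem~\ref{abcThm}.

%%%%%%%%%%%%%%%%%%%%
\section{The unconditional cases}\label{UncSec}
%%%%%%%%%%%%%%%%%%%%

In this section, we prove Theorem~\ref{UncThm}.

Part (i). By~\cite[Cor.~5 and Sect.~5.5]{EJMO}, the Laurent polynomial $m^{r/s}_q$ is monic and palindromic of degree $r+s-1$. Suppose that $m^{r/s}_q$ and $m^{r'/s'}_q$ agree at a given $q>0$. If $r+s\neq r'+s'$, then $q$ is a root of an integer polynomial whose extreme coefficients are $\pm1$, so $q$ is a unit.

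Otherwise, put $N=r+s=r'+s'$. On the torus $M_q$, the function $j\mapsto\ell\bigl((N-j)u+jv\bigr)$ is strictly convex on the integers. It is symmetric about $N/2$, because an isometry exchanges $u$ and $v$. So it is injective for $j\leq N/2$, and~\eqref{qTr} gives $r=r'$ and $s=s'$.

Part (ii). Let $\tau_0$ be a trace that is not an algebraic integer. The field $\Q(\tau_0)$ has a non-archimedean absolute value with $|\tau_0|>1$: a $p$-adic one if $\tau_0$ is algebraic, and the one given by the degree otherwise. Extend it to the field generated by all the traces.

Since $\kappa=0$, Lemma~\ref{TropLem} gives a non-zero linear form $L$ with $\log^+|\tau(v)|=|L(v)|$. With suitable signs, the classes of the geodesics of a given length therefore lie on one line $L=\mathrm{const}$. If this line passes through the origin, it carries at most one geodesic. If not, the strict triangle inequality shows that it contains at most two integer classes of the same length.

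%%%%%%%%%%%%%%%%%%%%
\section{Further directions}\label{FurSec}
%%%%%%%%%%%%%%%%%%%%

\subsection{Removing the hypothesis}

Vojta's conjecture enters only through Proposition~\ref{HProp}(iii). For Markov numbers, the case of Section~\ref{Dim3} is the concrete assertion that the pairs of triples with a common maximum are not Zariski dense in $X\times_{\mathbb A^1}X$. We do not know how to prove it. Our argument also gives no bound for the largest exception, so it cannot yet be combined with computations such as~\cite{TZ}.

\subsection{Other surfaces}

Rivin conjectured that the multiplicities in the simple length spectrum of every hyperbolic surface are bounded; see~\cite{GMS}. Relative character varieties of surfaces with boundary are log Calabi--Yau in every genus~\cite{Wha}. It would be interesting to know whether the analysis of subvarieties in Section~\ref{ProofSec} extends to them.

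\end{document}
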